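# The query complexity of finding stationary points in every dimension above ten

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, how many value-and-gradient queries are needed to find an ε-stationary point of a nonconvex function on $\mathbb R^d$, for every $d\ge 11$. With Lipschitz derivatives through order one, two and three, the answers are respectively

$$\epsilon^{-2},\qquad \min\{d^{1/3}\epsilon^{-3/2},\ \epsilon^{-7/4}\},\qquad \min\{d^{1/2}\epsilon^{-4/3},\ \epsilon^{-5/3}\}.$$

The upper bounds are deterministic, and the lower bounds hold for all randomized algorithms. In particular, gradient descent is already optimal in dimension 11, and the logarithm in the known $\epsilon^{-5/3}\log(1/\epsilon)$ rate is unnecessary.

## 1. Results

Consider $f\in C^p(\mathbb R^d)$ such that $f(0)-\inf f\le\Delta$, $\nabla f$ is $L_1$-Lipschitz, and $D^pf$ is $L_p$-Lipschitz. A query at any $x$ returns $f(x)$ and $\nabla f(x)$. An algorithm has a fixed query budget and must output a point, not necessarily queried, with $\|\nabla f\|\le\epsilon$. A randomized algorithm must succeed with probability at least $2/3$ on every such $f$. Computation between queries is exact and free. Put

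$$N=\Delta L_p^{1/p}\epsilon^{-(p+1)/p},\qquad \kappa=L_1L_p^{-1/p}\epsilon^{-(p-1)/p}.$$

**Theorem 1.** For every $p\ge1$ there are $c_p,C_p>0$ with the following property. If $d\ge11$, $\kappa\ge1$ and $N\ge C_p$, every randomized algorithm needs $c_pN$ queries, even if queries return derivatives of all orders.

Thus gradient descent and the regularized $p$th-order methods of [14] are optimal in dimension 11.

**Theorem 2.** Let $p\in\{2,3\}$, $d\ge11$, $\kappa\ge1$ and $N\ge C\kappa^{1/(p-1)}$, where $C$ is an absolute constant. The deterministic and randomized query complexities are both

$$\Theta\Big(N\min\big\{d^{(p-1)/(p+1)},\ \sqrt\kappa\big\}\Big).$$

For fixed $\Delta,L_1,L_p$, the hypotheses on $N$ and $\kappa$ hold for all small $\epsilon$, uniformly in $d$.

### Previous results and what is new

**Unrestricted dimension.** Carmon et al. [2] obtained the rates $\epsilon^{-7/4}$ and $\epsilon^{-5/3}$, each with a logarithmic factor. Li and Lin [4] removed the first logarithm. Xiong, Jerad and Cartis [1] made the second rate parameter-free and asked whether its logarithm can be removed. Both exponents were shown to be optimal by Zhou [5] for deterministic algorithms, and in [6, 7] for randomized ones. The randomized bounds of [6] use dimensions of order $\epsilon^{-5}$ and $\epsilon^{-14/3}$.

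We remove the remaining logarithm, including for parameter-free methods. We also show that the exact dimension thresholds have order $\epsilon^{-3/4}$ and $\epsilon^{-2/3}$.

**Fixed dimension.** The $\Omega(N)$ bound of [3] needs dimension polynomial in $1/\epsilon$. When function values are available, the best fixed-dimensional lower bound I know is $\Omega(1/\epsilon)$, which is tight for deterministic algorithms in the plane [11]. Chewi, Bubeck and Salim [12] conjectured that randomized gradient-only methods need $\epsilon^{-2}$ queries in the plane. This was refuted in [6]. Theorem 1 proves that bound in dimension 11, for a much stronger oracle.

**Intermediate dimension.** For $p=3$, the known upper bounds were $\tilde O(d\epsilon^{-4/3})$ [10] and $O(d^2+d^{4/3}\epsilon^{-4/3})$ [6], besides those inherited from $p=2$. Both sides of our $\Theta(\sqrt d\,\epsilon^{-4/3})$ bound are new.

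For $p=2$, Adil et al. [8] achieved $\tilde O(d+d^{1/3}\epsilon^{-3/2})$. Wu et al. [9] proved matching bounds for the underlying gradient–Hessian tradeoff, above a logarithmic dimension threshold and with no bound on $L_1$. I claim no priority for the exponent $1/3$ or for the $p=2$ upper bound. What is new for $p=2$ is the lower bound with prescribed $L_1$, from constant dimension up to the crossover.

Dimensions $3\le d\le10$, and the dependence on $d$ for $p\ge4$, are not settled here. Our constants are very far from optimized.

### Methods

Section 2 hides a valley inside nested plateaus that slope backwards. Hidden paths are a classical tool [13]. The nesting lets the valley become arbitrarily deep while all higher derivatives stay bounded.

Sections 3 and 4 block the valley with locks whose keys are parts of an inverse Wishart matrix. The analysis builds on the elimination argument of Braverman et al. [15].

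Section 5 gives the algorithm. It combines lazy Hessians [8, 16], the "convex until proven guilty" principle [2], control of third derivatives by the Hessian [17], and accumulating regularization [18].

Throughout, $c,C,C_k$ are positive constants independent of dimension and of the problem parameters. Norms of derivatives are operator norms.

## 2. A hidden valley in constant dimension

Fix $\ell\ge10$ and a large length $T$. We use a time variable $t$, a position $y\in\mathbb R^\ell$, and a parameter $z\in[0,1]$. The valley is open when $z=0$ and blocked when $z=1$.

### 2.1 Ingredients

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0.1]$ and to $1$ on $[0.9,\infty)$, with $\chi'\le2$.

Let $\psi$ be smooth and convex, zero on $(-\infty,1]$, equal to $s^{3/2}$ on $[4,T^{0.78}]$, and affine beyond $2T^{0.78}$. The last property is obtained by smoothly cutting off $\psi''$. Then $\psi$ is superadditive on $[0,\infty)$, and $\psi'\ge3$ wherever $\psi\ge8$. Moreover, for $s\ge0$,

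$$\psi'(s)\le C\min\{\sqrt s,\ (1+\psi(s))^{1/3},\ T^{0.39}\},\qquad |\psi^{(k)}|\le C_k\quad(k\ge2).\tag{1}$$

A *tube* with axis $\gamma$ is the function $\psi(\|y-\gamma(t)\|)$.

Let $\sigma$ be smooth and concave, with $\sigma(s)=s$ for $s\le-1$ and $\sigma(s)=0$ for $s\ge1$. Define the smooth minimum

$$\mu_\tau(a,b)=b+\tau\sigma((a-b)/\tau).$$

It equals $\min(a,b)$ when $|a-b|\ge\tau$. Its partial derivatives are nonnegative and sum to one, and

$$\min(a,b-\tau)\le\mu_\tau(a,b)\le\min(a,b).\tag{2}$$

Call $a$ *active* if $a\le b+\tau$, and $b$ active if $b\le a+\tau$.

For a length $\tau\le T$, put

$$H=\tau^{1.14},\qquad w=\tau^{0.875},\qquad v=\tau^{0.77},\qquad\bar\tau=\tau^{0.88}.$$

Bars denote the same quantities for $\bar\tau$. For a large absolute constant $\tau_0$ and all $\tau\ge\tau_0$,

$$\psi(v)>H+2\tau>5\tau,\qquad\bar H>5\tau,\qquad\bar v\le\bar w=v\le w/16.\tag{3}$$

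Along any sequence $\tau,\bar\tau,\bar{\bar\tau},\dots$ of lengths at least $\tau_0$, the $(-\beta)$th powers sum to $O_\beta(\tau_0^{-\beta})$ for each $\beta>0$. We call this *summing over levels*.

### 2.2 Blocks

A *block* of length $\tau\ge\tau_0$ is a random function $h\ge0$ on $[0,\tau]\times\mathbb R^\ell\times[0,1]$, together with an *exit* $u$ uniform in the ball $\|u\|\le w/4$. A point is *visible* if $h<H$ there. Blocks are defined recursively.

If $\bar\tau<\tau_0$, the block is a *leaf*:

$$h=\psi\big(\|y-\chi(3t/\tau-1)u\|\big)+2Hz\,\chi(3t/\tau)\chi(3-3t/\tau).$$

Otherwise, divide $[0,\tau]$ into the consecutive segments

$$\text{entry},\ \text{child }1,\ \text{connector }1,\ \dots,\ \text{child }K,\ \text{connector }K,\ \text{exit}.$$

Children have length $\bar\tau$. Connectors and the exit segment have length $2w$. Take $K$ maximal subject to the entry having length at least $2w$.

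Draw independent blocks $(h_k,u_k)$ of length $\bar\tau$. Let $c_1=0$, and independently draw centers $c_2,\dots,c_{K+1}$ uniformly from the ball of radius $w/4$. Set $u=c_{K+1}$. With $t'$ the time elapsed in the current segment, define $a(t,y,z)$ to be:

- on the entry, $\psi(\|y\|)$;
- on child $k$, $h_k(t',y-c_k,z)$;
- on connector $k$, the tube with axis $(1-s)(c_k+u_k)+sc_{k+1}$, where $s=\chi(t'/(2w))$;
- on the exit segment, $\psi(\|y-u\|)$.

All these axes move at speed at most one. Finally, with $r(t)=w\chi(t/(2w))$, put

$$B=2\tau+2t+\psi(\|y\|-r(t))+2H\chi\Big(\frac{t-\tau+2w}{2w}\Big),\qquad h=\mu_\tau(a,B).\tag{4}$$

The leaves of a block occupy deterministic time intervals, whose lengths and separations are at least one. We have $K\bar\tau\ge\tau(1-C\tau^{-0.005})$. Summing over levels shows that the number $\mathcal L$ of leaves satisfies $c\tau\le\mathcal L\le\tau$.

The function $h$ depends on $z$ only at times inside leaves and away from their endpoints. Also $|\partial_zh|\le C$.

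**Lemma 3.** Every block is smooth and has the following properties.

(a) For $t\le1$, $h=\psi(\|y\|)$. For $t\ge\tau-1$, $\min(h,H)=\min(\psi(\|y-u\|),H)$.

(b) $h\ge\psi(\|y\|-w)$.

(c) At visible points, $\|Dh\|\le C\tau^{0.4}$ and $\|D^kh\|\le C_k$ for $k\ge2$.

(d) At visible points with $z=0$,

$$\partial_th\le\|\nabla_yh\|\quad\text{if }h\le8,\qquad \partial_th+2\|\nabla_yh\|\ge2\quad\text{if }h>8.$$

*Proof.* Every tube of speed at most one satisfies (d), since $|\partial_th|\le\psi'=\|\nabla_yh\|$. Leaves have bounded length, so they satisfy all four statements. For other blocks we use induction and two observations.

**(A)** *Between the entry and exit segments, $a$ is active only where $\|y\|<w$ and $a<\bar H$.*

Indeed, there $B\le4\tau+\psi(\|y\|-w)$ and $a\ge\psi(\|y\|-w/2)$. If $\|y\|\ge w$, superadditivity and (3) give $a>B+\tau$. If $\|y\|<w$, then $B+\tau\le5\tau<\bar H$.

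**(B)** *At a visible point, each active argument is below $H+2\tau$.*

This follows from (2). In particular, at a visible point of the exit segment, $a$ is active only if $\|y-u\|<v$.

The function $a$ can fail to be smooth only at the right endpoint of a child. By (a), the two formulas differ near that time only where both are at least $\bar H$. By (A), both are then inactive. Hence $h$ is smooth.

For (a), note that $B\ge a+2\tau$ when $t\le1$, and $B\ge2H+2\tau$ when $t\ge\tau-1$. Property (b) follows from (2).

For (d), if $h\le8$ then $h=a$ nearby, and the claim is inherited. If $h>8$, then $a>8$, so $a$ satisfies the second inequality wherever it is active. So does $B$, since $0\le r'\le1$. Where $a$ is active, $\nabla_ya$ and $\nabla_yB$ are nonnegative multiples of a common vector: in the entry both are radial, and elsewhere $\nabla_yB=0$ by (A) and (B). The inequality therefore passes to the convex combination $Dh$.

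For (c), use (1) and (B). Higher derivatives of $r$ and of the axes are $O(1/w)$, while $H/w\le\tau^{0.4}$ and $H/w^2\le1$. So, where active, $B$ and the tubes have first derivative $O(\tau^{0.4})$ and higher derivatives $O(1)$. Active children are visible by (A). The chain rule gives

$$D^kh=\sigma'D^ka+(1-\sigma')D^kB+E_k.$$

Here $E_1=0$. Each term of $E_k$ is $\tau^{1-i}\sigma^{(i)}$ times a product of $i\ge2$ derivatives of $a-B$ of order below $k$, and it vanishes unless both arguments are active. By induction on $k$, we get $\|E_k\|=O(\tau^{-0.2})$. Summing over levels proves (c). ∎

### 2.3 The global function

The *root* is the non-leaf construction with $\tau=T$, with two changes: omit the last term of $B$, and declare every point visible. Now (A) also holds on the exit segment, and $\psi'\le CT^{0.39}$ everywhere. The proof above therefore gives (c) and (d) at all points.

Extend $h$ by $\psi(\|y\|)$ for $t<0$. Choose a smooth $\vartheta$ with $0\le\vartheta'\le1$, equal to $t$ for $t\le T-1$ and constant for $t\ge T$. Define

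$$F(t,y,z)=h(\vartheta(t),y,z)+t-2\vartheta(t).$$

Since $0\le\partial_th\le2$ on the exit segment,

$$F(0,0,0)=0,\qquad F\ge-T,\qquad|\partial_zF|\le C,\qquad\|D^kF\|\le C_k\quad(k\ge2).$$

Let $z=0$. If $h>8$, property (d) gives $\partial_tF\ge1-2\|\nabla_yF\|$. If $h\le8$ and $t\le T-1$, it gives $\partial_tF\le\|\nabla_yF\|-1$. In the remaining case, $h=\psi(\|y-u\|)\le8$. Consequently,

$$\|\nabla_{t,y}F(t,y,0)\|<1/3\quad\Longrightarrow\quad\|y-u\|\le4.\tag{5}$$

### 2.4 Almost every leaf must be opened

Consider a game on a block or on the root, with two kinds of move.

- A *probe* $(t,y,z)$ returns the value and all derivatives of $h$ if the point is visible, and "invisible" otherwise. It *opens* a leaf if $t$ lies in that leaf and $z<1$.
- A *guess* $\hat u$ wins, and ends the game, if $\|\hat u-u\|\le2v$.

The *cost* is the number of leaves opened plus $2^{-\ell}$ times the number of moves. The *profit* is $(\mathcal L-\text{cost})_+\mathbf 1_{\rm win}$.

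**Lemma 4.** Every strategy has expected profit at most $\mathcal L/100$.

*Proof.* Let $\beta(\tau)\mathcal L$ be the supremum of the expected profit. We may assume that the strategy is deterministic and stops after $q=2^\ell\mathcal L$ moves.

A uniform point of the ball of radius $w/4$ lies in a given ball of radius $2v$ with probability at most $\eta=(8v/w)^\ell$. Since $\ell\ge10$,

$$q\eta\le\tau(16\tau^{-0.105})^\ell\le16^{10}\tau^{-0.05}.$$

We show that $\beta(\tau)\le q\eta$ for leaves, and $\beta(\tau)\le\beta(\bar\tau)+q\eta$ otherwise. Summing over levels, with $\tau_0$ large, then proves the lemma.

In a leaf, we may assume that all probes have $z=1$, since opening the leaf forfeits the profit. Answers for $t\le\tau/3$ do not depend on $u$. Later points are invisible unless $\|y-u\|\le v$. So the moves follow a fixed sequence until one comes within $2v$ of $u$. This has probability at most $q\eta$.

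For any other block, fix a child $k$. Say that a move *passes* $k$ in the following two cases.

(i) It is a probe in connector $k$ with $s\le1/2$, and $\hat u=(y-sc_{k+1})/(1-s)-c_k$ is within $2\bar v$ of $u_k$.

(ii) It is a winning guess, or it is a probe later than the times in (i) that lies within $v$ of the current axis (in a connector or the exit segment) or within $2v$ of the current center (in a child).

By (A), (B), (3) and Lemma 3(b), a probe after child $k$ that does not pass $k$ is answered as if $h=B$. Define the *truncated run* by answering every probe after child $k$ in this way and rejecting every guess. It agrees with the real run up to and including the choice of the first passing move.

The truncated run is independent of $c_{k+1},\dots,c_{K+1}$. Each of its moves has type (ii) with probability at most $\eta$. To see this, note that the relevant axis, center or exit involves one of these centers with coefficient at least $1/2$. Given everything else, type (ii) confines that center to a ball of radius $2v$.

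The truncated run also defines a randomized strategy for child $k$'s game. Sample everything outside that child, forward the probes inside it, and submit the vectors $\hat u$ from (i) as guesses. By (A), the child's answers suffice to compute the parent's answers.

Let $\text{cost}_k$ be the real cost incurred in child $k$ and connector $k$. Suppose the real run wins and the truncated run has no move of type (ii). Then the first passing move has type (i), and the child's strategy wins at cost at most $\text{cost}_k$. Hence

$$\mathbb E\big[(\bar{\mathcal L}-\text{cost}_k)_+\mathbf 1_{\rm win}\big]\le\bar{\mathcal L}\,(\beta(\bar\tau)+q\eta).$$

Sum over $k$, using $\mathcal L=K\bar{\mathcal L}$ and $\sum_k\text{cost}_k\le\text{cost}$. ∎

**Proof of Theorem 1.** Take $\ell=d-1$ and $f=F(\cdot,\cdot,0)$. By (5), an algorithm that finds a $1/4$-stationary point with $Q$ queries wins the root game at cost at most $2Q+1$. Thus $\frac23(\mathcal L-2Q-1)\le\mathcal L/100$, and $Q\ge cT$.

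It remains to rescale. Suppose that $f$ has initial gap at most $T+1$, $\|D^2f\|\le C\kappa$ and $\|D^{p+1}f\|\le C$, and that it is hard at a constant accuracy $\epsilon_0$. Set

$$\tilde f(x)=\frac{\epsilon r}{\epsilon_0}f(x/r),\qquad r=C'(\epsilon/L_p)^{1/p}.\tag{6}$$

For $C'$ large and $T=cN$, with constants depending on $p$, the function $\tilde f$ belongs to our class. Its $\epsilon$-stationary points correspond to the $\epsilon_0$-stationary points of $f$. ∎

## 3. Locks from a Wishart matrix

Write $\mathcal W_n(\nu)$ for the law of $G^\top G$, where $G$ is a $\nu\times n$ standard Gaussian matrix and $\nu\ge n$. We use the following standard facts about $W\sim\mathcal W_n(\nu)$. The first three are in [19] and the last is in [20].

**(W1)** We can write $W=\begin{pmatrix}\xi^2&\xi g^\top\\ \xi g&gg^\top+W'\end{pmatrix}$ with independent $\xi^2\sim\chi^2_\nu$, $g\sim N(0,I)$ and $W'\sim\mathcal W_{n-1}(\nu-1)$.

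**(W2)** Let $R$ be a fixed $n\times k$ matrix of rank $k$, and let $\Sigma=R^\top R$. Then $R^\top W^{-1}R$ has the law of $\Sigma^{1/2}S^{-1}\Sigma^{1/2}$, where $S\sim\mathcal W_k(\nu-n+k)$.

**(W3)** The density of $W^{-1}$ at $Y\succ0$ is
$$\frac{(\det Y)^{-(\nu+n+1)/2}e^{-\operatorname{tr}(Y^{-1})/2}}{2^{\nu n/2}\pi^{n(n-1)/4}\prod_{i=0}^{n-1}\Gamma((\nu-i)/2)}.$$

**(W4)** Each of the bounds $s_{\min}(G)\ge\sqrt\nu-\sqrt n-2$ and $s_{\max}(G)\le\sqrt\nu+\sqrt n+2$ fails with probability at most $e^{-2}$.

**Lemma 5.** Let $n\ge12k$ and $W\sim\mathcal W_n(n+2k)$. Fix $E\in\mathbb R^{n\times k}$ with orthonormal columns. Suppose an algorithm makes at most $n/2$ adaptive matrix–vector products with $W$ and outputs $Z$. Then, for every $\delta>0$,

$$\Pr\big\{\|E^\top W^{-1}E-Z\|_F\le\delta/\sqrt k\big\}\le(C\delta)^{k(k+1)/2}.$$

*Proof.* We may assume that the algorithm is deterministic and makes $\lfloor n/2\rfloor$ products. After $j$ products we maintain an identity

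$$E^\top W^{-1}E=Z_j+R_j^\top W_j^{-1}R_j.$$

Here $Z_j$ and $R_j$ are determined by the revealed information. Given that information, $W_j\sim\mathcal W_{n-j}(n+2k-j)$. Moreover, any product with $W$ can be computed from one product with $W_j$. Initially $Z_0=0$, $R_0=E$ and $W_0=W$.

By rotation invariance, we may take the next product with $W_j$ to be along $e_1$. Reveal $\xi$ and $g$ from (W1), and put $W_{j+1}=W'$. If $R_j$ has first row $b^\top$ and remaining rows $R'$, block inversion maintains the identity with

$$Z_{j+1}=Z_j+bb^\top/\xi^2,\qquad R_{j+1}=R'-gb^\top/\xi.$$

Let $D_j=\det(R_j^\top R_j)$. The ratio $D_{j+1}/D_j$ is unchanged when $R_j$ is multiplied on the right by an invertible matrix. To compute it, we may therefore assume that $R_j$ has orthonormal columns and $b=\beta e_1$, with $|\beta|\le1$. Only the first column then changes. Projecting it away from the others gives

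$$D_{j+1}/D_j=\|r-\beta g'/\xi\|^2,\qquad\|r\|^2=1-\beta^2,\quad g'\sim N(0,I_\nu),\quad\nu=n-j-k.$$

For $\lambda\ge0$ and fixed $s$,

$$\mathbb Ee^{-\lambda\|r+sg'\|^2}=(1+2\lambda s^2)^{-\nu/2}e^{-\lambda\|r\|^2/(1+2\lambda s^2)}\le\big(1+2\lambda(s^2+\|r\|^2/\nu)\big)^{-\nu/2}.$$

Integrating against $\lambda^{k-1}\,d\lambda$ shows that the $(-k)$th moment of $\|r+sg'\|^2$ is at most that of $(s^2+\|r\|^2/\nu)\chi^2_\nu$. Using convexity of $x^{-k}$, we obtain, conditionally on the past,

$$\mathbb E(D_{j+1}/D_j)^{-k}\le\frac{\beta^2\mathbb E\xi^{2k}+(1-\beta^2)\nu^k}{(\nu-2k)^k}\le\Big(\frac{n-j+4k}{n-j-3k}\Big)^k\le e^{28k^2/n}.$$

So the final determinant $D$ satisfies $\mathbb ED^{-k}\le e^{14k^2}$. By Jensen's inequality, also $\mathbb ED^{-(k+1)/2}\le e^{14k^2}$.

By (W2), the conditional law of $E^\top W^{-1}E$ is an affine image of the law of $S^{-1}$, where $S\sim\mathcal W_k(3k)$. On symmetric matrices this affine map has Jacobian $D^{(k+1)/2}$. By (W3) and Stirling's formula, the density of $S^{-1}$ is at most

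$$e^{Ck^2}k^{2k^2-5k^2/4}=e^{Ck^2}k^{3k^2/4}.$$

The symmetric matrices in a Frobenius ball of radius $\delta/\sqrt k$ have volume at most $(C\delta k^{-3/2})^{k(k+1)/2}$. Multiplying this volume by the density bound and by $\mathbb ED^{-(k+1)/2}$ proves the lemma. ∎

Now let $p\in\{2,3\}$. Let $m$ be even and larger than an absolute constant, and put $n=\lfloor m^{(p+1)/2}/100\rfloor\ge6m$. Let $\Pi:\mathbb R^n\to\mathbb R^m$ select the first $m$ coordinates.

Draw $W\sim\mathcal W_n(n+m)$ conditioned on

$$\frac{m^2}{25n}I\preceq W\preceq9nI,\qquad\|\Pi W^{-1}\Pi^\top\|\le9/m.$$

By (W2) and (W4), this event has probability at least $1-3e^{-2}>1/2$. Define

$$A=34\,UWU,\qquad U=\operatorname{diag}\big(m^{-1/2}I_m,\ \sqrt n\,m^{-1}I_{n-m}\big).$$

The two diagonal blocks of the positive definite matrix $A^{-1}$ have norms at most $9/34$ and $25/34$. Also $\|A\|\le306n^2/m^2$. Hence

$$I\preceq A\preceq m^{p-1}I.\tag{7}$$

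Fix a maximal $\delta$-separated subset of $\mathbb R^m$. For $i\le m$, the *key* $\omega_i$ is a point of this set nearest to $\Pi A^{-1}e_i$. It lies within $\delta$ of that vector.

In a *round*, a player chooses $x'$, $x$ and $i$, and receives $Ax'$. If $\|\Pi x-\omega_i\|<3\delta$, the player also *opens lock $i$* and receives $\omega_i$.

**Lemma 6.** For a small absolute constant $\delta\in(0,1)$, the probability of opening at least $m/2$ locks within $n/2$ rounds is at most $1/100$.

*Proof.* Put $k=m/2$. For each of the first $k$ locks opened, give the player two pieces of advice: the round in which it is first opened, and its key. The key is specified among the at most $7^m$ net points within $3\delta$ of that round's $\Pi x$. There are at most $(n7^m)^k\le e^{Ck^2}$ advice strings.

Each fixed string turns the player into an algorithm that uses only products with $W$. With the correct string, this algorithm learns $\omega_i$ for all $i$ in some set $J$ of size $k$. Since $\Pi A^{-1}\Pi^\top=\frac m{34}\Pi W^{-1}\Pi^\top$, it then knows the $J\times J$ block of $W^{-1}$ to Frobenius error $17\delta/\sqrt k$.

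Apply Lemma 5, take a union bound over the strings and the sets $J$, and pay a factor of two for the conditioning. The probability is at most $e^{Ck^2}(C\delta)^{k(k+1)/2}$, which is below $1/100$ for small $\delta$. ∎

## 4. The lower bound in Theorem 2

Put

$$M=\min\{d^{2/(p+1)},\ \kappa^{1/(p-1)}\}.$$

We must prove a lower bound of $cNM^{(p-1)/2}$. If $M$ is bounded by a constant, Theorem 1 suffices. Otherwise, let $m$ be the largest even integer at most $M$, and take $n$ and $\delta$ from Section 3.

Build $F$ with $\ell=d-1-n\ge n$ and $T=cN$. The hypothesis on $N$ ensures that $\mathcal L\ge3m$.

**Construction.** Group consecutive leaves into *epochs* of $3m$ leaves, ignoring any remainder. Call the middle $m$ leaves of each epoch *locked*. Their total number $\mathcal L'$ is at least $\mathcal L/6$. Give each epoch $e$ an independent matrix $A_e$ with keys $\omega_{e,i}$. Choose the following smooth functions.

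- A cutoff $\theta_e(t)\in[0,1]$ is supported within the time span of epoch $e$ and equals one on its locked leaves. It satisfies $|\theta_e^{(j)}|\le C_jm^{-j}$.
- A force $\phi(t)\in\mathbb R^n$ equals $e_i$ on the $i$th locked leaf of each epoch. It has norm at most one and bounded derivatives.
- A radial truncation is given by $\pi_R(x)=R\varrho(\|x\|/R)\,x/\|x\|$. Here $0\le\varrho'\le1$, $\varrho(s)=s$ on $[0,1]$, and $\varrho$ is constant on $[2,\infty)$.

On the $i$th locked leaf of epoch $e$, set $z(t,x)=\chi(\|\Pi x-\omega_{e,i}\|/\delta-2)$. At all other times set $z=0$. Define

$$\Phi(t,x)=\tfrac12\|x\|^2-\langle\phi(t),\pi_R(x)\rangle+\tfrac12\sum_e\theta_e(t)^2\langle\pi_{Rm}(x),(A_e-I)\pi_{Rm}(x)\rangle,$$

$$f(t,y,x)=F(t,y,z(t,x))+\alpha\Phi(t,x).$$

We choose the absolute constant $\alpha$ small first, and then the absolute constant $R$ large.

**Regularity.** The function $f$ is smooth, because $F$ does not depend on $z$ near the endpoints of leaves. We have $f(0)=0$ and $f\ge-T-1$.

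The last term of $\Phi$ is $m^2$ times a function of $(t/m,x/m)$ whose derivatives are $O(m^{p-1})$, by (7). Its $j$th derivative is therefore $O(m^{p+1-j})$. Hence $\|D^2f\|\le C\kappa$ and $\|D^{p+1}f\|\le C$.

**Stationary points.** We claim that $\|\nabla f\|\le\alpha\delta$ implies $\|y-u\|\le4$.

The radial derivative of $f$ in $x$ is at least $\alpha(\|x\|-1)-C/\delta$. For $R$ large, this forces $\|x\|<R$, where both truncations are the identity. There are two cases.

*Case 1: $t$ lies in a locked leaf.* Let $A$, $e_i$ and $\omega$ be its matrix, force and key, and put $x^*=A^{-1}e_i$. Then

$$\nabla_xf=\alpha A(x-x^*)+\lambda\Pi^\top(\Pi x-\omega),$$

where $\lambda\ge0$, and $\lambda=0$ unless $\|\Pi x-\omega\|\ge2\delta$. Since $\|\Pi x^*-\omega\|\le\delta$, the second term has nonnegative inner product with $x-x^*$. As $A\succeq I$, it follows that $\|x-x^*\|\le\delta$. Thus $z=0$. Also $\partial_t\Phi=0$ in this case.

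*Case 2: $t$ lies in no locked leaf.* Then $z=0$ and $\|\nabla_x\Phi\|\le1$. At most one cutoff $\theta=\theta_e$ is nonzero; if there is none, omit the terms containing $\theta$. With $q=x^\top(A_e-I)x$,

$$\|x\|^2+\theta^2q=\langle\nabla_x\Phi+\phi,x\rangle\le2\|x\|.$$

So $\|x\|\le2$ and $\theta^2q\le1$. By (7) and $p\le3$, we have $\sqrt q\le2m$. Therefore

$$|\partial_t\Phi|\le2\|\phi'\|+|\theta'|\sqrt q\le C_0,$$

where $C_0$ does not depend on $R$.

Take $\alpha=1/(4+4C_0)$. In both cases $\|\nabla_{t,y}F(t,y,0)\|\le1/4$, and (5) proves the claim.

**Counting queries.** Suppose an algorithm finds an $\alpha\delta$-stationary point with probability $2/3$ using $Q$ queries. Let $X$ be the number of locked leaves that it opens.

Given the matrices, each query is one probe in the root game, and the output supplies a guess. The cost is at most $\mathcal L-\mathcal L'+X+2^{-\ell}(Q+1)$. Lemma 4 gives

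$$\tfrac23\mathcal L'-\mathbb EX-2^{-\ell}(Q+1)\le\mathcal L/100\le0.06\,\mathcal L'.$$

Now condition instead on everything except $A_e$. Queries outside epoch $e$ do not involve $A_e$. Each of the $Q_e$ queries inside it can be answered with one round of the lock game, because a failed key test means that $z=1$ and $\nabla_xz=0$. By Lemma 6 and Markov's inequality, the expected number of locks opened in this epoch is at most $0.51m+2m\,\mathbb EQ_e/n$. Summing over epochs gives

$$\mathbb EX\le0.51\,\mathcal L'+2mQ/n.$$

Together these inequalities yield $0.09\,\mathcal L'\le3m(Q+1)/n$. Hence $Q\ge cTm^{(p-1)/2}$. Rescaling by (6) completes the proof. ∎

## 5. The upper bound in Theorem 2

Notation in this section is independent of Sections 2–4, except for $M$. Rescale so that $\epsilon=L_p=1$, $L_1=\kappa$ and $\Delta=N$.

At a point $x$, let $\mathcal T=D^3f(x)$ if $p=3$, and $\mathcal T=0$ if $p=2$. The degree-$p$ Taylor polynomial of $f$ has error at most $\|s\|^{p+1}/6$, and

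$$\|\nabla^2f(x+s)-\nabla^2f(x)-\mathcal T[s]\|\le\|s\|^{p-1}.\tag{8}$$

For a unit vector $v$, averaging the two Taylor expansions gives

$$v^\top\nabla^2f(y)v\le-\rho^{p-1}/4\quad\Longrightarrow\quad\min_\pm f(y\pm\rho v/2)\le f(y)-\rho^{p+1}/96.\tag{9}$$

A *drop of size $\rho\ge1$* from $x$ is a point $x'$ with $\|x'-x\|\le C\rho$ and $f(x')\le f(x)-c\rho^{p+1}$.

**Hessian products.** For any $\eta>0$, we can make exact products with some symmetric $H$ satisfying $\|H-\nabla^2f(x)\|\le\eta$, at two queries per product.

To do so, orthonormalize the requested directions as $v_1,v_2,\dots$. By (8), a central difference gives $w_i$ within $\eta/\sqrt{2d}$ of $\nabla^2f(x)v_i$. Define $v_j^\top Hv_i=v_j^\top w_i$ for $j\ge i$, and extend by symmetry. Then $Hv_i$ is computable as soon as $w_i$ is known. Completing the basis afterwards defines a matrix with Frobenius error at most $\eta$. In particular, $2d$ queries give a whole approximate Hessian.

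**Proposition 7.** Let $1\le m\le\kappa^{1/(p-1)}$. Assume one of the following.

(a) $m^{p-1}=\kappa$ and $H_0=0$.

(b) We know a symmetric $H_0$ with $\|H_0-\nabla^2f(x_0)\|\le1$, where $\|x-x_0\|\le m$ and $f(x_0)\le f(x)+m$.

Then a deterministic routine finds either a drop from $x$ of some size $\rho$, using $O(m^{(p-1)/2}+\log\rho)$ queries, or a $1$-stationary point, using $O(m^{(p-1)/2}+\log\kappa)$ queries.

*Proof.* Fix a large constant $K$, then a small constant $\eta\le1/4$, and take $H$ as above. Constants in drops and query counts may depend on $\eta$. The other constants do not. Set

$$\rho_j=2^j,\qquad\lambda_j=\rho_j^{p-1},\qquad R_j=\max(m,\rho_j),\qquad\Lambda_j=KR_j^{p-1},$$

$$B_j=H+\lambda_jI,\qquad P_j=2(H_0+\Lambda_jI),\qquad\mu_j=\frac{\lambda_j}{12\Lambda_j},\qquad k_j=\lceil(\eta\mu_j)^{-1/2}\rceil.$$

Let $J$ be the least $j\ge0$ with $\lambda_j\ge\kappa$. Start with $y_0=x$ and the subspace $V=\{0\}$. Stage $j=0,\dots,J$ takes

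$$g_j=\nabla f(y_j)+\sum_{i<j}\lambda_is_i,$$

computes a step $s_j\in V$, and sets $y_{j+1}=y_j+s_j$. The stage also performs several tests. We show that any failed test yields a drop of size at least $2^j$, which the routine then returns.

**Step 1: curvature tests.** Test that $H_0\succeq-\Lambda_jI/2$. Then add to $V$ the vectors $(P_j^{-1}B_j)^iP_j^{-1}g_j$ for $0\le i\le k_j$, and compute $H$ on $V$. Test that, as quadratic forms on $V$,

$$H\succeq-\lambda_jI/2,\qquad H\preceq2H_0+\Lambda_jI,\qquad H_0\preceq2H+\Lambda_jI.\tag{10}$$

If the first inequality in (10) fails, (9) gives a drop of size $\rho_j$.

The other three tests cannot fail in case (a). In case (b), by (8), a failure gives a unit direction of curvature at most

$$-\Lambda_j/2+3+2R_j^{p-1}\le-\Lambda_j/4$$

at a known point $y\in\{x_0,\,2x-x_0,\,2x_0-x\}$.

Every cubic polynomial satisfies $q(-1)+16q(1/2)+q(2)=9q(0)+9q(1)$. Hence

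$$f(2x-x_0)+16f\big(\tfrac{x+x_0}2\big)+f(2x_0-x)\le18f(x)+CR_j^{p+1}.$$

Either one of these three points has value at most $f(x)-R_j^{p+1}$, or $f(y)\le f(x)+CR_j^{p+1}$ with $C$ independent of $K$. In the latter case, apply (9) at $y$ with $\rho=K^{1/(p-1)}R_j$. For $K$ large, either case gives a drop of size $R_j$.

If all the tests pass, then $P_j\succ0$, and on $V$ we have

$$B_j\succeq\lambda_jI/2,\qquad\mu_jP_j\preceq B_j\preceq P_j.\tag{11}$$

Write $\|w\|_j^2=w^\top B_jw$ for $w\in V$.

**Step 2: computing $s_j$.** Omit the index $j$. Put $\hat B=P^{-1/2}BP^{-1/2}$ and $\hat g=P^{-1/2}g$. Let $q$ be the polynomial of degree $k-1$ defined by

$$q(\sin^2\varphi)=\Big(\frac{\sin k\varphi}{k\sin\varphi}\Big)^2.$$

Then $q(0)=1$, and $0\le q(\theta)\le\eta\mu/\theta$ on $(0,1]$. With the polynomial $\tilde q(\theta)=(q(\theta)-1)/\theta$, define

$$s=P^{-1/2}\tilde q(\hat B)\hat g\in V,\qquad r=g+Bs,\qquad a=(s^\top Bs)^{1/2}.$$

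Let $\tilde B$ be the compression of $\hat B$ to $P^{1/2}V$. Its spectrum lies in $[\mu,1]$ by (11). Polynomials of degree at most $k$ in $\hat B$ and in $\tilde B$ agree on $\hat g$. Diagonalizing $\tilde B$ gives $\hat g^\top\tilde B^{-1}\hat g\le4a^2$, and then

$$a^2\le-g^\top s,\qquad\|P^{-1/2}r\|\le2\eta\sqrt\mu\,a,\qquad\|P^{-1/2}g\|\le2a.\tag{12}$$

**Step 3: value tests.** At stage $0$, test that $a_0\le\eta$. If this fails, put $w=s_0/a_0$ and $\varphi(t)=f(x+tw)-f(x)$. Then $\|w\|\le\sqrt2$, and for $|t|\le1$,

$$\varphi(t)\le b_1t+b_3t^3+Ct^2,\qquad b_1\le-\eta.$$

For $0<t\le1/2$ this gives $8\varphi(t)+\varphi(-2t)\le-6\eta t+12Ct^2$. Taking $t$ to be a small multiple of $\eta$ yields a drop of size one.

At stages $j\ge1$ with $p=3$, let $\bar y=(y_{j-1}+y_j)/2-x$. We test for the estimate

$$|\mathcal T[\bar y,s_{j-1},s_j]|\le C\rho_j^{-2}\|\bar y\|_j\|s_{j-1}\|_j\|s_j\|_j\tag{13}$$

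as follows. It is trivial if one of the three vectors vanishes. Otherwise, rescale them to $w_1,w_2,w_3$ with $\|w_i\|_j=\rho_j^2$. Evaluate $f(x+tw)$ for all $w=\pm w_1\pm w_2\pm w_3$ and $t\in\{\pm1,\pm2\}$.

We have $\|w\|\le C\rho_j$, so any value at most $f(x)-\rho_j^4$ gives a drop of size $\rho_j$. Suppose there is none. Taylor's formula gives

$$f(x+tw)-f(x)\le b_1t+b_3t^3+C\rho_j^4,\qquad b_3=\mathcal T[w,w,w]/6.$$

Thus $|b_1+b_3|$ and $|2b_1+8b_3|$ are $O(\rho_j^4)$, and so is $|b_3|$. Polarization gives (13).

**Step 4: convergence.** Suppose that all tests pass. We prove by induction that $a_j\le4^{-j}\eta$.

The induction hypothesis and (11) give $\sum_{i<j}\|s_i\|\le2\eta$. By (8),

$$g_j=r_{j-1}+\mathcal T[\bar y,s_{j-1}]+e,\qquad\|e\|\le3\eta\|s_{j-1}\|.$$

We bound the inner product of each term with $s_j$.

- Since $\mu_{j-1}P_{j-1}\preceq\mu_jP_j$, (11) and (12) give $|r_{j-1}^\top s_j|\le2\eta a_{j-1}a_j$.
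- By (11), $|e^\top s_j|\le6\eta a_{j-1}a_j$.
- By (11) at stage $i$, we have $\|s_i\|_j\le\sqrt2\,2^{j-i}a_i$. Hence $\|\bar y\|_j\le C\rho_j\eta$, and (13) bounds the cubic term by $C\eta a_{j-1}a_j$.

Therefore $a_j^2\le-g_j^\top s_j\le C\eta a_{j-1}a_j$. For small $\eta$ this gives $a_j\le a_{j-1}/4$.

At the last stage $\|P_J\|\le C\lambda_J$. Using (11) and (12),

$$\|\nabla f(y_J)\|\le\|g_J\|+\sum_{i<J}\lambda_i\|s_i\|\le C\sum_{i\le J}\sqrt{\lambda_i}\,a_i\le C\eta\le1.$$

The routine returns $y_J$.

Finally, stage $j$ uses $O(1+(m/2^j)^{(p-1)/2})$ queries. Stages $0$ through $j$ therefore use $O(m^{(p-1)/2}+j)$ in total. ∎

**Completing the proof of Theorem 2.** Start at $0$ and apply Proposition 7 repeatedly with $m=M$, moving to each drop. The sizes of the drops sum to $O(N)$. So all calls together use $O(NM^{(p-1)/2}+\log\kappa)$ queries, and $\log\kappa=O(N)$ by hypothesis.

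If $M^{p-1}=\kappa$, use case (a). Otherwise $d=M^{(p+1)/2}$, and we use case (b). Compute $H_0$ at the start, and recompute it at the current point whenever a condition in (b) fails.

Each drop decreases $f$ by at least a constant times the distance moved. So $f$ falls by at least $cM$ between recomputations. These therefore cost $O(d(1+N/M))=O(NM^{(p-1)/2})$ queries in total. ∎

**Corollary 8.** Given only $\epsilon\le1$, a deterministic algorithm finds an $\epsilon$-stationary point in $O(\epsilon^{-5/3})$ queries. The implied constant depends on $\Delta,L_1,L_3$, but not on $d$.

*Proof.* Run case (a) with $p=3$ and a common guess $L$ for $L_1$ and $L_3$, starting from $L=1$. Whether or not the guess is valid, a call uses $O((L/\epsilon)^{1/3})$ queries, and its claimed outcome can be checked with one more query. If it produces neither a valid drop nor a stationary point, double $L$ and repeat from the same point.

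Doubling stops once $L\ge\max(L_1,L_3)$. In the original units, each valid drop decreases $f$ by at least $c\epsilon^{4/3}L^{-1/3}$. The bound follows. ∎

This answers the question in [1] about removing the logarithm.

## References

1. S. Xiong, S. Jerad, C. Cartis. A parameter-free first-order algorithm for non-convex optimization with $\tilde O(\epsilon^{-5/3})$ global rate. arXiv:2605.02127.
2. Y. Carmon, J. Duchi, O. Hinder, A. Sidford. "Convex until proven guilty": dimension-free acceleration of gradient descent on non-convex functions. ICML, 2017.
3. Y. Carmon, J. Duchi, O. Hinder, A. Sidford. Lower bounds for finding stationary points I. *Math. Program.*, 2020.
4. H. Li, Z. Lin. Restarted nonconvex accelerated gradient descent: no more polylogarithmic factor in the $O(\epsilon^{-7/4})$ complexity. *JMLR*, 2023.
5. D. Zhou. Sharp first-order lower bounds for higher-order smooth nonconvex optimization. arXiv:2606.05438.
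6. H. Zhou, M. Sugiyama, T. Suzuki. Finding stationary points under higher-order smoothness: trapping algorithms and first-order lower bounds. arXiv:2610.02791.
7. H. Zhang et al. Matching randomized first-order bounds for higher-order smooth nonconvex optimization. arXiv:2610.17074. See also arXiv:2610.00245 for $p=2$.
8. D. Adil, B. Bullins, A. Sidford, C. Zhang. Balancing gradient and Hessian queries in non-convex optimization. arXiv:2510.20786.
9. W. Wu et al. Gradient-Hessian query tradeoffs: matching lower bounds in logarithmic dimension. arXiv:2610.22208.
10. O. Hinder. Cutting plane methods can be extended into nonconvex optimization. COLT, 2018.
11. A. Hollender, M. Zampetakis. The computational complexity of finding stationary points in non-convex optimization. arXiv:2310.09157.
12. S. Chewi, S. Bubeck, A. Salim. On the complexity of finding stationary points of smooth functions in one dimension. arXiv:2209.07513.
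13. S. Vavasis. Black-box complexity of local minimization. *SIAM J. Optim.*, 1993. S. Bubeck, D. Mikulincer. How to trap a gradient flow. COLT, 2020.
14. E. Birgin, J. Gardenghi, J. Martínez, S. Santos, Ph. Toint. Worst-case evaluation complexity for unconstrained nonlinear optimization using high-order regularized models. *Math. Program.*, 2017.
15. M. Braverman, E. Hazan, M. Simchowitz, B. Woodworth. The gradient complexity of linear regression. COLT, 2020.
16. N. Doikov, E. Chayti, M. Jaggi. Second-order optimization with lazy Hessians. ICML, 2023.
17. Yu. Nesterov. Superfast second-order methods for unconstrained convex optimization. *JOTA*, 2021.
18. Z. Allen-Zhu. How to make the gradients small stochastically. NeurIPS, 2018.
19. R. Muirhead. *Aspects of Multivariate Statistical Theory*, Chapter 3. Wiley, 1982.
20. K. Davidson, S. Szarek. Local operator theory, random matrices and Banach spaces, Theorem II.13. In *Handbook of the Geometry of Banach Spaces*, 2001.
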